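\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,geometry,enumitem}
\setenumerate[1]{label=\textup{(\roman*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Ground states and minimal mass blow--up for the Chern--Simons--Schr\"odinger equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the optimizers of the planar Ladyzhenskaya--Gagliardo--Nirenberg inequality with self--generated magnetic field, for every mass below that of the Jackiw--Pi soliton. They exist, they are unique up to invariances, and they are positive and radially decreasing. Consequently, for every coupling above the self--dual one, the threshold for global existence in the energy space for the Chern--Simons--Schr\"odinger equation is the mass of a radial standing wave. We also find all the solutions that blow up at this mass. No symmetry is assumed. The proofs rest on a rearrangement of the modulus that keeps track of the circulation of the phase, followed by a comparison of radial profiles as functions of the enclosed mass.
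\end{abstract}

\noindent{\em Keywords:} Chern--Simons--Schr\"odinger equation, anyons, sharp interpolation inequalities, uniqueness of ground states, minimal mass blow--up, symmetric decreasing rearrangements.

\section{Introduction}

This paper is concerned with the standing waves of least mass of the equation
\begin{equation}\label{CSS}
i\partial_t u=-D_u\cdot D_u u+A_0[u]u-2g|u|^2u,\quad (x,t)\in\R^2\times\R,
\end{equation}
where $u$ is complex--valued, $g$ is a real parameter, $D_u=\nabla-iA[u]$, and
\[
A[u](x)=\frac1{2\pi}\int_{\R^2}\frac{(x-y)^\perp}{|x-y|^2}|u(y)|^2\dd y,\qquad
A_0[u](x)=\frac1{\pi}\int_{\R^2}\frac{(x-y)^\perp}{|x-y|^2}\cdot J_u(y)\dd y,
\]
with $J_u=\im(\bar uD_uu)$. This is the Chern--Simons--Schr\"odinger equation of Jackiw and Pi \cite{JP}, written in the Coulomb gauge. Since $\curl A[u]=|u|^2$, the particles carry their own magnetic flux. For this reason the model also arises in the average--field description of anyons \cite{LR}.

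The flow preserves the \emph{mass} $M(u)=\|u\|_2^2$ and the \emph{energy}
\[
E_g(u)=K(u)-gN(u),\qquad\text{where}\quad K(u)=\|D_uu\|_2^2,\quad N(u)=\|u\|_4^4.
\]
The dilations $u\mapsto\lambda u(\lambda\,\cdot)$ preserve $M$ and multiply both $K$ and $N$ by $\lambda^2$. Hence, whether a state of mass $m$ can collapse depends on the position of $g$ with respect to the best constant
\begin{equation}\label{gstar}
g_*(m)=\inf\Big\{\frac{K(u)}{N(u)}:\ u\in H^1(\R^2;\C),\ M(u)=m\Big\}.
\end{equation}
We call \emph{optimizers} the functions that attain this infimum.

Let us first recall two cases that are well understood. If the gauge field is removed, \eqref{CSS} is the cubic Schr\"odinger equation. The optimizers are then given by a radial ground state \cite{Weinstein}, which is unique \cite{Kwong}. Its mass is the threshold for global existence, and the solutions that blow up at that mass are explicit \cite{Merle}.

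The second case is the \emph{self--dual} coupling $g=1$. Bogomolny's inequality gives $K\geq N$, with equality for the Jackiw--Pi soliton $2/(1+|x|^2)$, whose mass is $4\pi$. Ataei, Lundholm and Nguyen \cite{ALN} studied \eqref{gstar} in the equivalent form $\gamma_*(\beta)=2\pi\beta\,g_*(2\pi\beta)$. They proved that $g_*(m)=1$ if and only if $m\geq4\pi$. In that range, they showed that optimizers exist only when $m$ is a multiple of $4\pi$, and they found all of them.

The range $0<m<4\pi$ is the one that governs \eqref{CSS} for $g>1$, and much less is known about it. Optimizers were obtained in \cite{ALN} for small $m$. Most other results assume symmetry from the start. Radial standing waves were constructed in \cite{BHS}. Liu and Smith \cite{LS} proved that equivariant solutions scatter below the least mass of a standing wave in the same symmetry class, and Li and Liu \cite{LL} described the equivariant solutions at that mass. To our knowledge, it has remained open whether breaking the symmetry lowers the threshold, and whether the least mass standing wave is unique, even among radial functions.

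In this work we settle both questions, for all $m\in(0,4\pi)$. We show that optimizers exist and that they all come from a single positive radial function. We then deduce the sharp threshold for global existence in $H^1$, and the analogue of Merle's theorem, for every $g>1$.

Our starting point is the method that L\'opez--Mart\'inez \cite{LM} devised for dark--bright solitons. There, one lifts $u=\rho e^{i\theta}$, rearranges the modulus, and builds a new phase that is tied to the old one only through an integral quantity. The strict inequalities gained in this way exclude dichotomy. In \cite{LM} the integral quantity is the momentum. Here it is the circulation of the phase along the level curves of $\rho$, which is fixed by the mass they enclose.

The resulting inequality, Lemma~\ref{lemma:rearr}, has a predecessor for constant magnetic fields. It goes back to Erd\H{o}s \cite{Erdos}, and a version with a positive part like ours was recently used by Wu and Zhang \cite{WZ} for the magnetopolaron. As in those works, the rearrangement bounds $K$ from below by a functional that may be smaller than the radial energy, so a second step is needed. Since our field depends on $u$, we carry out this step by taking the enclosed mass as the independent variable.

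The same variable yields uniqueness. Two radial optimizers cannot cross in a suitable phase plane, by the classical cut and paste argument for minimizers. We then show that this ordering is incompatible with a Pohozaev identity. Playing an ordering against integral identities is in the spirit of \cite{FLS}.

Section~\ref{sec:statements} contains the precise statements, and Section~\ref{sec:rearr} collects the facts on rearrangements that we use. We study the curve $m\mapsto g_*(m)$ in Section~\ref{sec:properties} and minimizing sequences in Section~\ref{sec:compactness}. The main results are proved in Section~\ref{sec:proof}.

\medskip
\noindent{\bf Notation:} Integrals without a domain are taken over $\R^2$, and $\|\cdot\|_p$ is the norm of $L^p(\R^2)$. We write $r=|x|$, $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $s_+=\max\{s,0\}$. Radial functions are identified with their profiles. Given a mass $m$, we set $\beta=m/(2\pi)$.

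\section{Functional setting and main results}\label{sec:statements}

For $m>0$, we consider the sets
\[
\X_m=\{u\in H^1(\R^2;\C):M(u)=m\},\quad
\X_m^0=\{f\in\X_m: f\geq0\text{ is radial and nonincreasing}\}.
\]
The map $|u|^2\mapsto A[u]$ is linear and bounded from $L^1\cap L^3$ to $L^\infty$, so $K$ is smooth on $H^1$. The Hardy--Littlewood--Sobolev inequality gives $\|A[u]\|_4\leq C\|u\|_2\|u\|_4$. Therefore,
\begin{equation}\label{HLS}
\|A[u]u\|_2^2\leq CM(u)N(u),\qquad \|\nabla u\|_2^2\leq2K(u)+CM(u)N(u).
\end{equation}
If $f\in H^1$ is real and radial, then
\begin{equation}\label{radial}
A[f]=\frac{a(r)}{r^2}x^\perp,\qquad a(r)=\int_0^rf(s)^2s\dd s,\qquad K(f)=\int\Big((f')^2+\frac{a^2f^2}{r^2}\Big)\dd x.
\end{equation}
The letter $a$ always denotes the function associated in this way with the profile at hand.

Equation \eqref{CSS} is the Hamiltonian flow of $E_g$. For the statements on dynamics, and only for those, we rely on the following known result. The references use the unknown $\sqrt2u$.

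\begin{theorem}[\cite{Lim,BBS}]\label{thm:cauchy}
For every $u_0\in H^1(\R^2;\C)$, equation \eqref{CSS} has a unique maximal solution $u\in C([0,T);H^1)$ with $u(0)=u_0$. If $T<\infty$, then $\|u(t)\|_{H^1}$ is unbounded on $[0,T)$. The mass and the energy are conserved, and $\partial_t|u|^2=-2\dive J_u$. If $|x|u_0\in L^2$, then
\begin{equation}\label{virial}
\int|x|^2|u(t)|^2\dd x=\int|x|^2|u_0|^2\dd x+4t\int x\cdot J_{u_0}\dd x+4t^2E_g(u_0).
\end{equation}
\end{theorem}

Well--posedness is due to Lim \cite{Lim}. The virial identity \eqref{virial} is proved in \cite{BBS} for regular solutions, and it passes to $H^1$ by the usual approximation.

Our first result describes the minimizing curve. Its strict monotonicity plays the role of a strict subadditivity inequality.

\begin{theorem}\label{thm:properties}
The following properties hold for $m\in(0,4\pi)$.
\begin{enumerate}
\item One has $g_*(m)>1$, and the infimum in \eqref{gstar} is attained in $\X_m^0$.
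\item The function $m(g_*(m)-1)$ is nonincreasing in $m$, and $mg_*(m)$ is a concave function of $m^2$.
\item The map $g_*$ is a strictly decreasing homeomorphism from $(0,4\pi)$ onto $(1,\infty)$.
\end{enumerate}
\end{theorem}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $m\in(0,4\pi)$ and $g=g_*(m)$. There exists a smooth positive function $Q_m\in\X_m^0$ such that the optimizers in \eqref{gstar} are exactly the functions
\[
e^{i\vartheta}\lambda Q_m(\lambda(x-x_1)),\qquad\vartheta\in\R,\ \lambda>0,\ x_1\in\R^2.
\]
The function $f=Q_m$ decays exponentially, satisfies $-f'>af/r$ for all $r>0$, and solves
\begin{equation}\label{ODE}
-\Delta f+\Big(\frac{a^2}{r^2}+V+\omega\Big)f=2gf^3,\qquad V(r)=2\int_r^\infty\frac{a(s)f(s)^2}{s}\dd s,
\end{equation}
with $\omega=1$. Moreover, $e^{it}Q_m$ is a solution to \eqref{CSS}.
\end{theorem}

Given $g>1$, let $m_g\in(0,4\pi)$ be the unique mass with $g_*(m_g)=g$.

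\begin{theorem}\label{thm:dynamics}
Let $g>1$ and $u_0\in H^1(\R^2;\C)$.
\begin{enumerate}
\item If $M(u_0)<m_g$, the solution to \eqref{CSS} is global and bounded in $H^1$.
\item If $M(u_0)=m_g$, the solution blows up at the finite time $T>0$ if and only if
\begin{equation}\label{blowup}
u_0(x)=e^{i\vartheta-i|x-x_0|^2/(4T)}\lambda Q_{m_g}(\lambda(x-x_1)),
\end{equation}
for some $\vartheta\in\R$, $\lambda>0$ and $x_0,x_1\in\R^2$.
\end{enumerate}
\end{theorem}

A few remarks on these statements may be useful. By Theorem~\ref{thm:properties}, $m_g$ is also the least mass of a nontrivial \emph{radial} function with $E_g\leq0$. Thus, breaking the symmetry does not lower the threshold. The restriction $m<4\pi$ cannot be dropped, since for larger masses the optimizers either fail to exist or include nonradial functions \cite{ALN}. The data \eqref{blowup} generate pseudoconformal transforms of the standing wave, a way of producing blow--up that was used for this equation in \cite{Huh}.

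Two related questions are not addressed here. We do not prove scattering below $m_g$, and our uniqueness statement concerns optimizers rather than all positive solutions to \eqref{ODE}.

\section{Basics of symmetric decreasing rearrangements}\label{sec:rearr}

For $u\in L^2(\R^2;\C)$, let $u^\star$ be the nonnegative, radial and nonincreasing function such that $|\{u^\star>t\}|=|\{|u|>t\}|$ for all $t>0$. We refer to \cite{LiebLoss} for the following facts.

\begin{proposition}\label{prop:basic}
If $G:[0,\infty)\to[0,\infty)$ is continuous and nondecreasing with $G(0)=0$, then $(G\circ|u|)^\star=G\circ u^\star$ and $\int G(|u|)\dd x=\int G(u^\star)\dd x$.
\end{proposition}

We also need the P\'olya--Szeg\H{o} inequality, together with the description of its equality case by Brothers and Ziemer \cite{BZ} (see also \cite{BF}).

\begin{theorem}\label{thm:PS}
If $h\in H^1(\R^2)$ is nonnegative, then $h^\star\in H^1(\R^2)$ and $\|\nabla h^\star\|_2\leq\|\nabla h\|_2$. If equality holds and $\nabla h^\star\neq0$ a.e., then $h$ is a translate of $h^\star$.
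\end{theorem}

\section{Properties of the minimizing curve}\label{sec:properties}

Given $u\in H^1(\R^2;\C)$, we write $\rho=|u|$, and we define $w=J_u/\rho$ on $\{\rho>0\}$ and $w=0$ elsewhere. Then $|D_uu|^2=|\nabla\rho|^2+|w|^2$ a.e. Wherever a lifting $u=\rho e^{i\theta}$ exists, $w=\rho(\nabla\theta-A[u])$.

The function $u$ has no zeros in $\{\rho>t\}$. Hence, the circulation of $\nabla\theta-A[u]$ along the boundary of this set depends only on the mass it contains. We use this fact in the following weak form, which is proved in the Appendix.

\begin{lemma}\label{lemma:circ}
Let $u\in H^1(\R^2;\C)$, let $\eta:[0,\infty)\to[0,1]$ be a Borel function, and set $H(t)=\int_0^t\eta(s)s\dd s$. Then,
\[
\int\eta(\rho)\,w\cdot\nabla^\perp\rho\dd x=\int H(\rho)\rho^2\dd x.
\]
\end{lemma}

If $u=f\in\X_m^0$, then $w=-A[f]f$ and $w\cdot\nabla^\perp f=|f'|af/r$. Taking $\eta=1$, we get $N(f)=2\int|f'|af/r\dd x$, and thus
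\begin{equation}\label{bogomolny}
K(f)=N(f)+\int\Big(|f'|-\frac{af}{r}\Big)^2\dd x.
\end{equation}
Rearranging will only preserve the positive part of the last term. Accordingly, we introduce
\[
R(f)=\int\Big(|f'|-\frac{af}{r}\Big)_+^2\dd x,\qquad \mu(m)=\inf_{f\in\X_m^0}\frac{R(f)}{N(f)}.
\]

\begin{lemma}\label{lemma:rearr}
Let $m>0$, $u\in\X_m$ and $f=u^\star$. Then $K(u)\geq N(f)+R(f)$. Assume in addition that equality holds, that $f$ is positive and of class $C^1$, and that $|f'|>af/r$ for all $r>0$. Then $u=e^{i\vartheta}f(\cdot-x_1)$ for some $\vartheta\in\R$ and $x_1\in\R^2$.
\end{lemma}

\begin{proof}
Let $\eta$ and $H$ be as in Lemma~\ref{lemma:circ}, and set $\Lambda(t)=\int_0^t(1-\eta(s)^2)^{1/2}\dd s$. Expanding the square and using that lemma, we obtain
\begin{equation}\label{identity}
K(u)=\|\nabla\Lambda(\rho)\|_2^2+2\int H(\rho)\rho^2\dd x+\|w-\eta(\rho)\nabla^\perp\rho\|_2^2.
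\end{equation}
By Proposition~\ref{prop:basic} and Theorem~\ref{thm:PS}, we have $\|\nabla\Lambda(\rho)\|_2\geq\|\nabla\Lambda(f)\|_2$. By Proposition~\ref{prop:basic} and Lemma~\ref{lemma:circ} applied to $f$,
\[
\int H(\rho)\rho^2\dd x=\int H(f)f^2\dd x=\int\eta(f)|f'|\frac{af}{r}\dd x.
\]
Therefore, with $p=|f'|$ and $q=af/r$,
\begin{equation}\label{lower}
K(u)\geq\int\Big((1-\eta(f)^2)p^2+2\eta(f)pq\Big)\dd x.
\end{equation}

We now choose $\eta$. For $t>0$, define $r_t$ by $\pi r_t^2=|\{f>t\}|$. If $r_t>0$ and $f'(r_t)$ exists and is negative, we set $\eta(t)=\min\{1,q(r_t)/p(r_t)\}$. In all other cases we set $\eta(t)=1$. This is a Borel function. Whenever $f'(r)<0$ we have $r_{f(r)}=r$, so that $\eta(f)=\min\{1,q/p\}$ a.e. in $\{p>0\}$. The integrand in \eqref{lower} is then equal to $2pq+(p-q)_+^2$ a.e. Since $2\int pq\dd x=N(f)$, the inequality follows.

Under the additional assumptions, $\eta(f)=q/p<1$ for $r>0$. Thus $\nabla\Lambda(f)\neq0$ a.e., and $\Lambda$ is strictly increasing on $[0,f(0)]$. Equality forces $\|\nabla\Lambda(\rho)\|_2=\|\nabla\Lambda(f)\|_2$, so Theorem~\ref{thm:PS} shows that $\rho=f$ after a translation. Equality also forces the last term in \eqref{identity} to vanish, that is,
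\[
w=\eta(f)\nabla^\perp f=-A[f]f=-A[u]\rho.
\]
Hence $\im(\bar u\nabla u)=0$. The function $u/f\in H^1_{\mathrm{loc}}$ has modulus one, so its gradient vanishes and it is constant.
\end{proof}

The next lemma shows that profiles for which the positive part is active are not efficient. It is convenient to use the enclosed mass $\sigma=a(r)$ as a variable. If $f\in\X_m^0$, then $a$ is a $C^1$ diffeomorphism from the interval where $f>0$ onto $(0,\beta)$. We denote its inverse by $r(\sigma)$ and set $\varrho(\sigma)=f(r(\sigma))^2$. The function $\varrho$ is positive, nonincreasing and locally absolutely continuous, and $\varrho(\beta^-)=0$. From $\mathrm{d}\sigma=rf^2\dd r$, we get
\begin{equation}\label{lagr1}
r(\sigma)^2=2\int_0^\sigma\frac{\dd s}{\varrho(s)},\qquad \frac{|f'|}{f}=\frac{r|\varrho'|}{2},
\end{equation}
and consequently
\begin{equation}\label{lagr2}
\frac{N(f)}{2\pi}=\int_0^\beta\varrho\dd\sigma,\quad
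\frac{K(f)}{2\pi}=\int_0^\beta\Big(\frac{r^2|\varrho'|^2}{4}+\frac{\sigma^2}{r^2}\Big)\dd\sigma,\quad
\frac{R(f)}{2\pi}=\int_0^\beta\Big(\frac{r|\varrho'|}{2}-\frac\sigma r\Big)_+^2\dd\sigma.
\end{equation}
Conversely, let $\varrho$ have the properties above, define $r$ by \eqref{lagr1}, and assume that $r\varrho'\in L^2(0,\beta)$. Then $f(r(\sigma))=\sqrt{\varrho(\sigma)}$, extended by zero if $r(\beta^-)<\infty$, defines an element of $\X_m^0$.

\begin{lemma}\label{lemma:conc}
Let $f\in\X_m^0$ satisfy $|f'|<af/r$ on a set of positive measure. Then there exists $\tilde f\in\X_m^0$ with $R(\tilde f)\leq R(f)$ and $N(\tilde f)>N(f)$.
\end{lemma}

\begin{proof}
By assumption, $|\varrho'|<2\sigma/r^2$ on a subset of $(0,\beta)$ of positive measure. Define
\[
\tilde\varrho(\sigma)=\int_\sigma^\beta\max\Big\{|\varrho'(s)|,\frac{2s}{r(s)^2}\Big\}\dd s.
\]
Then $\tilde\varrho\geq\varrho$, with strict inequality near $\sigma=0$. The associated radius therefore satisfies $\tilde r\leq r$, and
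\[
\frac{\tilde r|\tilde\varrho'|}{2}\leq\max\Big\{\frac{r|\varrho'|}{2},\frac\sigma r\Big\}.
\]
The right--hand side belongs to $L^2(0,\beta)$, so $\tilde\varrho$ defines some $\tilde f\in\X_m^0$. Subtracting the inequality $\sigma/\tilde r\geq\sigma/r$, we find
\[
\frac{\tilde r|\tilde\varrho'|}{2}-\frac{\sigma}{\tilde r}\leq\Big(\frac{r|\varrho'|}{2}-\frac\sigma r\Big)_+.
\]
The conclusion follows from \eqref{lagr2}.
\end{proof}

We next solve the relaxed problem. This is where the bound $m<4\pi$ enters.

\begin{lemma}\label{lemma:relaxed}
For $m\in(0,4\pi)$, the infimum $\mu(m)$ is positive and attained. Moreover, $m\mu(m)$ is nonincreasing in $(0,4\pi)$.
\end{lemma}

\begin{proof}
We start with two observations. First, $R(f)>0$ for every $f\in\X_m^0$ with $m<4\pi$. Indeed, by monotonicity, $r^2f(r)^2\leq\frac83(a(r)-a(r/2))$, which tends to zero as $r\to0$ and as $r\to\infty$. An integration by parts then gives
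\[
\int_0^\infty\Big(|f'|-\frac{af}{r}\Big)fr^2\dd r=\beta-\frac{\beta^2}{2}>0.
\]
Second, multiplying $f$ by $c\geq1$ multiplies $a$ by $c^2$. Hence,
\begin{equation}\label{amplify}
\frac{R(cf)}{N(cf)}\leq\frac1{c^2}\frac{R(f)}{N(f)}.
\end{equation}

Let $\{f_n\}\subset\X_m^0$ be a minimizing sequence, dilated so that $N(f_n)=1$. Since $\|\nabla f_n\|_2\leq R(f_n)^{1/2}+\|A[f_n]f_n\|_2$, it is bounded in $H^1$ by \eqref{HLS}. Radial functions in $H^1$ embed compactly in $L^4$. Thus, along a subsequence, $f_n\to f$ weakly in $H^1$ and strongly in $L^4$, where $N(f)=1$ and $f\in\X_{m'}^0$ for some $m'\in(0,m]$.

The functions $a_n/r$ are uniformly bounded and converge pointwise to $a/r$. Therefore $-f_n'-a_nf_n/r$ converges weakly in $L^2$ to $-f'-af/r$. By convexity, $R(f)\leq\mu(m)$, and the first observation gives $\mu(m)>0$. Applying \eqref{amplify} with $c^2=m/m'$, we obtain
\[
\mu(m)\leq\frac{m'}{m}R(f)\leq\frac{m'}{m}\mu(m).
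\]
Hence $m'=m$ and $f$ is a minimizer. The last assertion follows from \eqref{amplify}.
\end{proof}

The three preceding lemmas reduce \eqref{gstar} to the radial class.

\begin{proposition}\label{prop:reduction}
Let $m\in(0,4\pi)$. Then $g_*(m)=1+\mu(m)$, and there is an optimizer in $\X_m^0$. If $u\in\X_m$ is any optimizer, then $f=u^\star$ is also an optimizer, $K(u)=N(f)+R(f)$, and $|f'|\geq af/r$ a.e.
\end{proposition}

\begin{proof}
Lemma~\ref{lemma:rearr} gives $g_*(m)\geq1+\mu(m)$. Let $f$ be any minimizer for $\mu(m)$. Since $R(f)>0$, Lemma~\ref{lemma:conc} implies that $|f'|\geq af/r$ a.e. By \eqref{bogomolny}, $K(f)=(1+\mu(m))N(f)$. Thus $g_*(m)=1+\mu(m)$ and $f$ is an optimizer.

If $u$ is an optimizer and $f=u^\star$, then
\[
(1+\mu(m))N(f)=K(u)\geq N(f)+R(f)\geq(1+\mu(m))N(f).
\]
So equality holds throughout, $f$ is a minimizer for $\mu(m)$, and the previous paragraph applies to it.
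\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:properties}]
Item (i) and the first part of (ii) follow from Lemma~\ref{lemma:relaxed} and Proposition~\ref{prop:reduction}. They imply that $g_*$ is strictly decreasing. By (i) and \eqref{radial},
\[
mg_*(m)=\inf_{h\in\X_1^0}\frac{\|\nabla h\|_2^2+m^2\|A[h]h\|_2^2}{N(h)}.
\]
This is an infimum of affine functions of $m^2$, so it is concave in $m^2$ and, in particular, continuous. By the Ladyzhenskaya inequality it is bounded below by a positive constant, whence $g_*(m)\to\infty$ as $m\to0$.

Finally, the function $f=2/(1+r^2)$ has mass $4\pi$ and satisfies $|f'|=af/r$. Thus $\|\nabla f\|_2^2=\|A[f]f\|_2^2=N(f)/2$. Testing with a multiple of $f$, we get
\[
g_*(m)\leq\frac12\Big(\frac{4\pi}{m}+\frac{m}{4\pi}\Big),
\]
so $g_*(m)\to1$ as $m\to4\pi$.
\end{proof}

\section{Compactness of minimizing sequences}\label{sec:compactness}

The following result is needed for the study of blow--up. It applies to arbitrary sequences, and its proof follows the concentration--compactness principle \cite{Lions}.

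\begin{theorem}\label{thm:compactness}
Let $m\in(0,4\pi)$, and let $\{u_n\}\subset\X_m$ satisfy $N(u_n)=1$ and $K(u_n)\to g_*(m)$. Then there exists $\{y_n\}\subset\R^2$ such that a subsequence of $u_n(\cdot+y_n)$ converges in $H^1$ to an optimizer.
\end{theorem}

\begin{proof}
Set $g=g_*(m)$. By \eqref{HLS}, the sequence is bounded in $H^1$. Since $N(u_n)=1$, vanishing does not occur. After translating and extracting a subsequence, we may thus assume that $u_n\to u\neq0$ weakly in $H^1$, a.e., and in $L^p_{\mathrm{loc}}$ for all $p<\infty$. Let $z_n=u_n-u$ and $m'=M(u)$, so that $M(z_n)\to m-m'$.

We claim that the energy splits. The function $|u_n|^2-|u|^2-|z_n|^2=2\re(\bar uz_n)$ tends to zero in $L^1\cap L^3$. Hence $A[u_n]-A[u]-A[z_n]\to0$ uniformly. Next, $A[z_n]$ is bounded in $L^\infty$, and for $|x|\leq\ell<L$ we have
\[
|A[z_n](x)|\leq C_L\|z_n\|^2_{L^6(B_L)}+\frac{C}{L-\ell}.
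\]
Thus $A[z_n]\to0$ locally uniformly, and $A[z_n]u\to0$ in $L^2$. Also $A[u]z_n\to0$ in $L^2$, because $A[u]\in L^4$ while $z_n$ is bounded in $L^4$ and tends to zero in $L^4_{\mathrm{loc}}$. It follows that
\[
D_{u_n}u_n=D_uu+D_{z_n}z_n+o(1)\ \text{ in }L^2,\qquad D_{z_n}z_n\rightharpoonup0\ \text{ in }L^2.
\]
Together with the Brezis--Lieb lemma for $N$, this gives
\[
E_g(u)+E_g(z_n)=E_g(u_n)+o(1)=o(1).
\]

For large $n$ we have $M(z_n)<m$, so $E_g(z_n)\geq0$ by Theorem~\ref{thm:properties}. Therefore,
\[
0\geq E_g(u)\geq(g_*(m')-g_*(m))N(u).
\]
Since $g_*$ is strictly decreasing, $m'=m$, and $u$ is an optimizer. Then $z_n\to0$ in $L^2$, hence in $L^4$, and $E_g(z_n)\to0$. We conclude from \eqref{HLS} that $\nabla z_n\to0$ in $L^2$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

Until the end of the proof of Theorem~\ref{thm:main}, we fix $m\in(0,4\pi)$ and $g=g_*(m)>1$. Thus $E_g\geq0$ on $\X_m$, with equality exactly at the optimizers. We first collect the properties of the radial ones. The strict inequality in (ii) is analogous to an inequality of Gustafson and Sigal \cite{GS} for magnetic vortices.

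\begin{lemma}\label{lemma:profile}
Let $f\in\X_m^0$ be an optimizer. Then the following hold.
\begin{enumerate}
\item The function $f$ is smooth and positive, and it solves \eqref{ODE} for some $\omega>0$. Moreover,
\begin{equation}\label{omega}
\omega m=gN(f)-2\|A[f]f\|_2^2,\qquad \lim_{r\to\infty}\frac{\log f(r)}{r}=-\sqrt\omega.
\end{equation}
\item For all $r>0$, one has $-f'>af/r$.
\item For all $r>0$,
\[
\Theta(r):=\int_0^r\Big(gf^4-\frac{2a^2f^2}{s^2}\Big)s\dd s-\frac g2r^2f(r)^4>0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Differentiating \eqref{radial} along real radial variations, we obtain \eqref{ODE} with a Lagrange multiplier $\omega\in\R$. The function $a/r$ is bounded. So is $V$, because $a(r)\leq Cr^{3/2}$ by H\"older's inequality. Elliptic regularity and the formulas
\[
\frac{a(r)}{r^2}=\int_0^1f(sx)^2s\dd s,\qquad \nabla V=-2\frac{a}{r^2}f^2x,
\]
show that $f$ is smooth. It is positive by the strong maximum principle.

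An integration by parts gives $\int Vf^2\dd x=2\|A[f]f\|_2^2$. Testing \eqref{ODE} with $f$ and using $E_g(f)=0$, we get
\[
\omega m=gN(f)-2\|A[f]f\|_2^2=\|\nabla f\|_2^2-\|A[f]f\|_2^2.
\]
This is positive, since $|f'|\geq af/r$ by Proposition~\ref{prop:reduction} and $R(f)>0$. Finally, $\Delta f=(\omega+o(1))f$ and $f\to0$ as $r\to\infty$. Comparison with multiples of $e^{-(\sqrt\omega\pm\varepsilon)r}$ gives the limit in \eqref{omega}.

(ii) The function $Y=-f'/f-a/r$ is nonnegative. In terms of $Y$, equation \eqref{ODE} reads
\[
Y'+\frac Yr-Y^2-\frac{2aY}{r}=(2g-1)f^2-V-\omega.
\]
Suppose that $Y(r_0)=0$ for some $r_0>0$. Then $Y'(r_0)=0$ and $f'=-af/r$ at $r_0$. Differentiating the equation at $r_0$, we find $Y''(r_0)=-4(g-1)af^2/r<0$. This is impossible at a minimum.

(iii) We claim that
\begin{equation}\label{pohozaev}
\Theta(r)=\frac{r^2}{2}\Big((f')^2-\frac{a^2f^2}{r^2}\Big)+(\omega+V)\Big(a-\frac{r^2f^2}{2}\Big).
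\end{equation}
Both sides vanish at $r=0$, and $\Theta'=-2a^2f^2/r-2gr^2f^3f'$. By \eqref{ODE} and $a'=rf^2$, the two terms on the right have derivatives
\[
(\omega+V)r^2ff'-2gr^2f^3f'-arf^4\qquad\text{and}\qquad-\frac{2a^2f^2}{r}+arf^4-(\omega+V)r^2ff',
\]
whose sum is $\Theta'$. This proves \eqref{pohozaev}. Its first term is positive by (ii). The second one is nonnegative because $f$ is nonincreasing.
\end{proof}

The dilation $\lambda f(\lambda r)$ has multiplier $\lambda^2\omega$, so we can always normalize $\omega=1$. The next lemma says that two different normalized optimizers never meet in the plane $(a,rf)$.

\begin{lemma}\label{lemma:crossing}
Let $f_1,f_2\in\X_m^0$ be optimizers with $\omega=1$. If $a_1(r_1)=a_2(r_2)$ and $r_1f_1(r_1)=r_2f_2(r_2)$ for some $r_1,r_2>0$, then $f_1=f_2$.
\end{lemma}

\begin{proof}
Let $\lambda=r_2/r_1$ and $\tilde f_2=\lambda f_2(\lambda\,\cdot)$. Then $\tilde f_2(r_1)=f_1(r_1)$ and $\tilde a_2(r_1)=a_1(r_1)$. Let $h$ be equal to $f_1$ for $r\leq r_1$ and to $\tilde f_2$ for $r\geq r_1$. Let $k$ be defined with the roles reversed. Both functions belong to $\X_m^0$. The function $a$ associated with $h$ is $a_1$ for $r\leq r_1$ and $\tilde a_2$ for $r\geq r_1$, and conversely for $k$. By \eqref{radial},
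\[
E_g(h)+E_g(k)=E_g(f_1)+E_g(\tilde f_2)=0.
\]
Both terms on the left are nonnegative, so $h$ is an optimizer.

By Lemma~\ref{lemma:profile}, each of the functions $f=h,f_1,\tilde f_2$ yields a solution on $(0,\infty)$ to the system
\[
f''=-\frac{f'}{r}+\Big(\frac{a^2}{r^2}+U-2gf^2\Big)f,\qquad a'=rf^2,\qquad U'=-\frac{2af^2}{r},
\]
with $U=V+\omega$. Since $f>0$, the first equation determines $U$ from $f$ and $a$. Hence the solution given by $h$ agrees with that of $f_1$ on $(0,r_1)$, and with that of $\tilde f_2$ on $(r_1,\infty)$. By the Cauchy--Lipschitz theorem, the three solutions coincide. Comparing the limits of $U$ at infinity, we get $\lambda=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:reduction}, there is an optimizer $Q_m\in\X_m^0$, which we normalize by $\omega=1$. Its properties are given by Lemma~\ref{lemma:profile}. It is a critical point of $E_g$ on the whole of $\X_m$, with multiplier $\omega=1$, so $e^{it}Q_m$ solves \eqref{CSS}.

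Let $u$ be any optimizer. By Proposition~\ref{prop:reduction} and Lemma~\ref{lemma:profile}, the function $f=u^\star$ is an optimizer that meets the additional assumptions of Lemma~\ref{lemma:rearr}. Thus $u=e^{i\vartheta}f(\cdot-x_1)$. It only remains to show that $\X_m^0$ contains a single optimizer with $\omega=1$.

Suppose that $f_1\neq f_2$ are two of them. We use the variable $\sigma\in(0,\beta)$ of \eqref{lagr1}, and set $v_j(\sigma)=r_j(\sigma)^2/2$, so that $v_j'=1/\varrho_j$. Then $(\log v_j)'=2/(r_jf_j(r_j))^2$. By Lemma~\ref{lemma:crossing}, the derivative of $\tau=v_2/v_1$ never vanishes. Exchanging the indices if necessary, we may assume that $\tau'<0$.

As $\sigma\to0$, the ratio $\tau$ has the finite limit $f_1(0)^2/f_2(0)^2$. On the other hand, the decay rate in \eqref{omega} implies that $\log(\beta-a_j(r))\sim-2r$ as $r\to\infty$. Hence $r_j(\sigma)\sim\frac12|\log(\beta-\sigma)|$ as $\sigma\to\beta$, for $j=1,2$, and so $\tau(\beta^-)=1$.

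In the present variables, the first identity in \eqref{omega} and Lemma~\ref{lemma:profile}~(iii) become
\begin{equation}\label{twofacts}
\int_0^\beta\Big(g\varrho_j-\frac{\sigma^2}{v_j}\Big)\dd\sigma=\beta,\qquad I(\sigma)-g\varrho_2^2v_2>0,\quad\text{where}\quad I(\sigma)=\int_0^\sigma\Big(g\varrho_2-\frac{s^2}{v_2}\Big)\dd s.
\end{equation}
We apply the elementary inequality $1/y\geq2z-z^2y$, valid for $y>0$, with
\[
y=v_1'=\frac{1}{\tau\varrho_2}-\frac{v_2\tau'}{\tau^2},\qquad z=\tau\varrho_2.
\]
It gives $\varrho_1\geq\tau\varrho_2+\varrho_2^2v_2\tau'$. Since also $1/v_1=\tau/v_2$, we deduce
\[
\beta=\int_0^\beta\Big(g\varrho_1-\frac{\sigma^2}{v_1}\Big)\dd\sigma\geq\int_0^\beta\big(I'\tau+g\varrho_2^2v_2\tau'\big)\dd\sigma=\beta-\int_0^\beta\big(I-g\varrho_2^2v_2\big)\tau'\dd\sigma.
\]
In the last step we integrated by parts, using $I(0)=0$, $I(\beta)=\beta$ and $\tau(\beta^-)=1$. By \eqref{twofacts} and $\tau'<0$, the right--hand side is strictly larger than $\beta$. This contradiction completes the proof.
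\end{proof}

With Theorems~\ref{thm:main} and \ref{thm:compactness} available, the description of blow--up follows the argument of \cite{Banica,HK} for the cubic equation. We include the details.

\begin{proof}[Proof of Theorem~\ref{thm:dynamics}]
Let $m=M(u_0)>0$ and $E=E_g(u_0)$. If $m<m_g$, then $g_*(m)>g$ and $E\geq(g_*(m)-g)N(u(t))$. Thus $N(u(t))$ and $K(u(t))$ are bounded, and (i) follows from \eqref{HLS} and Theorem~\ref{thm:cauchy}.

Now let $m=m_g$, so that $E_g\geq0$ on $\X_m$. Since $A[u]$ depends only on $|u|$, for real $\chi$ and $s$ we have
\begin{equation}\label{phase}
E_g(e^{is\chi}u)=E_g(u)+2s\int J_u\cdot\nabla\chi\dd x+s^2\int|u|^2|\nabla\chi|^2\dd x.
\end{equation}
This polynomial in $s$ is nonnegative. Bounding its discriminant and using the continuity equation, we get, for $\chi\in C_c^\infty(\R^2)$,
\begin{equation}\label{banica}
\Big|\frac{\mathrm{d}}{\mathrm{d}t}\int\chi|u(t)|^2\dd x\Big|\leq2\sqrt E\Big(\int|u(t)|^2|\nabla\chi|^2\dd x\Big)^{1/2}.
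\end{equation}

Assume that the solution blows up at $T<\infty$. By \eqref{HLS}, there exist $t_n\to T$ with $N(u(t_n))\to\infty$. Let $\lambda_n=N(u(t_n))^{-1/2}\to0$. The functions $\lambda_nu(t_n,\lambda_n\,\cdot)$ satisfy $N=1$ and $K=g+\lambda_n^2E$, so Theorem~\ref{thm:compactness} applies to them. Hence, along a subsequence, $|u(t_n,\cdot+\xi_n)|^2$ converges narrowly to $m\delta_0$ for some $\xi_n\in\R^2$.

Choose a cutoff function $0\leq\chi\leq1$ with $\int\chi|u_0|^2\dd x\geq3m/4$ and $2T\sqrt{Em}\,\|\nabla\chi\|_\infty\leq m/4$. By \eqref{banica}, $\int\chi|u(t_n)|^2\dd x\geq m/2$. Thus $\{\xi_n\}$ is bounded, and we may assume that it converges to some $x_0$. After a translation, $x_0=0$.

Next, take $\chi_L=|x|^2\psi(x/L)^2$, where $\psi\in C_c^\infty(\R^2)$ equals one near the origin. Then $|\nabla\chi_L|^2\leq C\chi_L$ uniformly in $L$, and $\int\chi_L|u(t_n)|^2\dd x\to0$. Integrating \eqref{banica} from $t$ to $t_n$, and letting first $n\to\infty$ and then $L\to\infty$, we obtain
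\[
\int|x|^2|u(t)|^2\dd x\leq C(T-t)^2,\quad 0\leq t<T.
\]
The polynomial \eqref{virial} therefore has a double root at $T$, and it equals $4E(T-t)^2$. In other words, $\int|x|^2|u_0|^2\dd x=4ET^2$ and $\int x\cdot J_{u_0}\dd x=-2ET$. By \eqref{phase},
\[
E_g(e^{i|x|^2/(4T)}u_0)=E-2E+E=0.
\]
So $e^{i|x|^2/(4T)}u_0$ is an optimizer, and Theorem~\ref{thm:main} gives \eqref{blowup}.

Conversely, let $u_0$ be given by \eqref{blowup}, with $x_0=0$ after a translation. The current of an optimizer is azimuthal about its center, so $\int x\cdot J\dd x=0$ for it. Then \eqref{phase} and \eqref{virial} give
\[
\int|x|^2|u(t)|^2\dd x=\Big(1-\frac tT\Big)^2\int|x|^2|u_0|^2\dd x.
\]
Hence the solution blows up at some time $T'\leq T$. By the first part, $u_0$ also has the form \eqref{blowup} with $T'$ in place of $T$. Comparing the phases, we conclude that $T'=T$.
\end{proof}

\section*{Appendix}

Here we justify the circulation identity for functions that are only in $H^1$.

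\begin{proof}[Proof of Lemma~\ref{lemma:circ}]
Fix $A=A[u]\in L^\infty$ and $B=\curl A=\rho^2\in L^2$. Assume first that $\eta$ is continuous with compact support in $(0,\infty)$. We claim that every $\phi\in H^1(\R^2;\C)$ satisfies
\begin{equation}\label{app}
\int\frac{\eta(|\phi|)}{|\phi|^2}\im\big(\bar\phi(\nabla-iA)\phi\big)\cdot\re\big(\bar\phi\nabla^\perp\phi\big)\dd x=\int H(|\phi|)B\dd x.
\end{equation}
If $\phi\in C_c^\infty$, the function $\zeta=H(|\phi|)$ is of class $C^1$ and has compact support in $\{\phi\neq0\}$. On this open set, the field $j=\im(\nabla\phi/\phi)-A$ satisfies $\curl j=-B$ in the sense of distributions. The left--hand side of \eqref{app} is $\int j\cdot\nabla^\perp\zeta\dd x$, which equals $\int\zeta B\dd x$ after an integration by parts.

Both sides of \eqref{app} are continuous with respect to $\phi\in H^1$. Indeed, the integrand on the left is bilinear in $(\nabla-iA)\phi$ and $\nabla\phi$, with coefficients that are bounded continuous functions of $\phi$. For the right--hand side, we use $|H(s)-H(t)|\leq\frac12|s^2-t^2|$. The claim follows by density, and $\phi=u$ gives the lemma for such $\eta$.

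The identity of the lemma is linear in $\eta$, and the value $\eta(0)$ plays no role in it. By dominated convergence, it is stable under bounded pointwise limits on $(0,\infty)$. The monotone class theorem extends it to all bounded Borel functions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALN} A.~Ataei, D.~Lundholm and D.-T.~Nguyen. A generalized Liouville equation and magnetic stability. arXiv:2404.09332.

\bibitem{Banica} V.~Banica. Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 3, 2004.

\bibitem{BBS} L.~Berg\'e, A.~de Bouard and J.-C.~Saut. Blowing up time-dependent solutions of the planar, Chern--Simons gauged nonlinear Schr\"odinger equation. \emph{Nonlinearity} 8, 1995.

\bibitem{BZ} J.~E.~Brothers and W.~P.~Ziemer. Minimal rearrangements of Sobolev functions. \emph{J. Reine Angew. Math.} 384, 1988.

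\bibitem{BF} A.~Burchard and A.~Ferone. On the extremals of the P\'olya--Szeg\H{o} inequality. \emph{Indiana Univ. Math. J.} 64, 2015.

\bibitem{BHS} J.~Byeon, H.~Huh and J.~Seok. Standing waves of nonlinear Schr\"odinger equations with the gauge field. \emph{J. Funct. Anal.} 263, 2012.

\bibitem{Erdos} L.~Erd\H{o}s. Rayleigh-type isoperimetric inequality with a homogeneous magnetic field. \emph{Calc. Var. Partial Differential Equations} 4, 1996.

\bibitem{FLS} R.~L.~Frank, E.~Lenzmann and L.~Silvestre. Uniqueness of radial solutions for the fractional Laplacian. \emph{Comm. Pure Appl. Math.} 69, 2016.

\bibitem{GS} S.~Gustafson and I.~M.~Sigal. The stability of magnetic vortices. \emph{Comm. Math. Phys.} 212, 2000.

\bibitem{HK} T.~Hmidi and S.~Keraani. Blowup theory for the critical nonlinear Schr\"odinger equations revisited. \emph{Int. Math. Res. Not.}, 2005.

\bibitem{Huh} H.~Huh. Blow-up solutions of the Chern--Simons--Schr\"odinger equations. \emph{Nonlinearity} 22, 2009.

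\bibitem{JP} R.~Jackiw and S.-Y.~Pi. Soliton solutions to the gauged nonlinear Schr\"odinger equation on the plane. \emph{Phys. Rev. Lett.} 64, 1990.

\bibitem{Kwong} M.~K.~Kwong. Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$. \emph{Arch. Rational Mech. Anal.} 105, 1989.

\bibitem{LL} Z.~Li and B.~Liu. On threshold solutions of the equivariant Chern--Simons--Schr\"odinger equation. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} 39, 2022.

\bibitem{LiebLoss} E.~H.~Lieb and M.~Loss. \emph{Analysis}. American Mathematical Society, second edition, 2001.

\bibitem{Lim} Z.~M.~Lim. Large data well-posedness in the energy space of the Chern--Simons--Schr\"odinger system. \emph{J. Differential Equations} 264, 2018.

\bibitem{Lions} P.-L.~Lions. The concentration-compactness principle in the calculus of variations. The locally compact case, parts 1 and 2. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1, 1984.

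\bibitem{LS} B.~Liu and P.~Smith. Global wellposedness of the equivariant Chern--Simons--Schr\"odinger equation. \emph{Rev. Mat. Iberoam.} 32, 2016.

\bibitem{LM} S.~L\'opez--Mart\'inez. Momentum--mass normalized dark--bright solitons to one dimensional Gross--Pitaevskii systems. arXiv preprint, 2025.

\bibitem{LR} D.~Lundholm and N.~Rougerie. The average field approximation for almost bosonic extended anyons. \emph{J. Stat. Phys.} 161, 2015.

\bibitem{Merle} F.~Merle. Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power. \emph{Duke Math. J.} 69, 1993.

\bibitem{Weinstein} M.~I.~Weinstein. Nonlinear Schr\"odinger equations and sharp interpolation estimates. \emph{Comm. Math. Phys.} 87, 1983.

\bibitem{WZ} S.~Wu and H.~Zhang. Axial symmetry and strong-field behavior of magnetopolaron ground states. arXiv:2610.11936.

\end{thebibliography}

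\end{document}
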